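# Singularity exponents of matrices in free semicircular variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Novikov–Shubin exponent of every centered matrix-valued semicircular element. It equals $2/(h+1)$, where $h$ is a Loewy length computed from the coefficient matrices. For an irreducible linear pencil with arbitrary mean, hermitian or not, we show that the only finite exponents are $1$, $4/3$ and $3/2$. It follows that a selfadjoint polynomial of degree $d$ in free semicircular variables has a Hölder continuous distribution function with the optimal exponent $1/d$. It also follows that no finite Novikov–Shubin invariant over a free group exceeds $3/2$. The proofs use the Dyson equation of the hermitized pencil.

## I. Introduction

The limiting spectrum of a polynomial in independent Wigner matrices is described by the same polynomial in free semicircular variables. Its density is algebraic [1], so it follows a power law near every point. The problem is to find the powers. In the language of $L^2$-invariants, one asks for the values of the Novikov–Shubin invariants [2]. They are known to be positive and rational, both here [1] and over free groups [3], but the algebraicity arguments do not identify them.

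Several special situations are understood. Alt, Erdős and Krüger [4] showed that square root edges and cubic root cusps are the only singularities when the covariance is flat. Linearizations of polynomials generally violate this assumption, and the edges of quadratic polynomials were treated separately in [5]. For degree $d$, Banna and Mai [6] obtained the Hölder exponent $1/(2^d-1)$. Krüger and Renfrew [7] found the singularity at the origin for centered matrices with independent entries. Their answer is the closest precedent for ours. It depends on the zero pattern of the variance profile, which no longer determines the exponent when entries are correlated. To our recollection, Kargin has also treated centered pencils with bounded density, and centered pencils in two variables, in 2026 preprints.

The hermitized Dyson equation has recently been applied to determinants and Brown measures [8–10]. We claim no priority for the mere boundedness of its solution in the irreducible case.

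In this work we solve the problem for all centered pencils, and we list the possible exponents of all irreducible pencils. For the remaining pencils we obtain sharp bounds but no exact formula.

Section II states the results. Section III extracts a block triangular structure from the Dyson equation. Section IV treats irreducible pencils and Section V treats reducible ones. Section VI contains examples.

## II. Main results

Let $s_1,\dots,s_g$ be free standard semicircular elements generating a tracial von Neumann algebra $(\mathcal M,\tau)$. For a rectangular matrix $X$ over $\mathcal M$ put
$$F_X(\lambda)=(\operatorname{tr}\otimes\tau)\,1_{(0,\lambda]}(|X|).$$
We write $\alpha(X)=\alpha$ if $F_X(\lambda)\asymp\lambda^\alpha$ as $\lambda\downarrow0$, and $\alpha(X)=\infty$ if $F_X$ vanishes near zero. The symbols $\asymp$ and $\lesssim$ denote inequalities up to constants. For positive matrices they refer to the order of quadratic forms.

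A *pencil* is a matrix
$$L=A_0+\sum_{i=1}^gA_i s_i,\qquad A_i\in M_{m\times n}(\mathbb C).$$
It is *centered* if $A_0=0$. Two pencils are *equivalent* if they differ by constant invertible factors on the left and right. For a subspace $\mathcal V\subset\mathbb C^n$ put $L\mathcal V=A_0\mathcal V+\dots+A_g\mathcal V$.

A square pencil is *full* if $\dim L\mathcal V\ge\dim\mathcal V$ for all $\mathcal V$. Subspaces giving equality are *tight*. A full pencil is *irreducible* if its only tight subspaces are $0$ and $\mathbb C^n$.

A maximal chain of tight subspaces puts a full pencil in block triangular form with irreducible diagonal blocks. Its *height*, or Loewy length, is the least number of diagonal blocks in an equivalent block triangular pencil whose diagonal blocks are direct sums of irreducible pencils.

For any pencil, the function $\dim\mathcal V-\dim L\mathcal V$ is supermodular. It therefore has a smallest maximizer $\mathcal V_-$ and a largest maximizer $\mathcal V_+$. The induced pencil
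$$\mathcal V_+/\mathcal V_-\longrightarrow L\mathcal V_+/L\mathcal V_-$$
is full. We call it the *core* of $L$. A full pencil is its own core.

**Theorem 1.** *Let $L$ be centered. If its core has size zero, then $\alpha(L)=\infty$. Otherwise*
$$\alpha(L)=\frac{2}{h+1},$$
*where $h$ is the height of the core.*

**Theorem 2.** *If $L$ is irreducible, then*
$$\alpha(L)\in\{1,\ 4/3,\ 3/2,\ \infty\}.$$
*The value $3/2$ occurs only if $L$ is equivalent to a hermitian pencil.*

**Theorem 3.** *Every matrix $X$ of polynomials in $s_1,\dots,s_g$ has $\alpha(X)\le3/2$ or $\alpha(X)=\infty$. A scalar polynomial $p$ with $k\geq1$ irreducible factors in the free algebra has $\alpha(p)\ge1/k$. If $p$ is irreducible, then $\alpha(p)\in\{1,4/3,3/2,\infty\}$.*

**Corollary 4.** *The law $\mu_p$ of a selfadjoint polynomial of degree $d\ge1$ satisfies*
$$\mu_p(I)\le C_p|I|^{1/d}$$
*for all intervals $I$. The exponent is optimal.*

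**Corollary 5.** *Every matrix over the complex group algebra of a free group has $\alpha\le3/2$ or $\alpha=\infty$. The value $3/2$ is attained.*

## III. The Dyson equation

### A. Preliminaries

We use two standard properties of spectral distribution functions [2, Section 2.1].

First, $\alpha$ is unchanged by multiplication with boundedly invertible matrices and by direct sum with a matrix having $\alpha=\infty$. Higman's linearization turns any polynomial matrix into a pencil by adding an identity block and multiplying by invertible polynomial matrices. It therefore preserves $\alpha$.

Second, for injective square matrices,
$$F_{XY}(\lambda\mu)\le F_X(\lambda)+F_Y(\mu).\tag{1}$$

Let $\mathbb E=\mathrm{id}\otimes\tau$. All sums over $i$ below run from $1$ to $g$. For a hermitian pencil $H=H_0+\sum H_is_i$ and $\operatorname{Im}z>0$, the Green's function $M=\mathbb E(H-z)^{-1}$ is the unique solution of
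$$M^{-1}=H_0-z-\sum H_iMH_i,\qquad \operatorname{Im}M>0,\tag{2}$$
by [11]. Taking imaginary parts gives
$$\operatorname{Im}M=M\Big(\operatorname{Im}z+\sum H_i(\operatorname{Im}M)H_i\Big)M^*.\tag{3}$$

We apply this at $z=\mathrm i\eta$ to the usual hermitization $H=\begin{pmatrix}0&L\\L^*&0\end{pmatrix}$. Then
$$M=\begin{pmatrix}\mathrm iU&B^*\\B&\mathrm iV\end{pmatrix},\qquad
M^{-1}=\begin{pmatrix}-\mathrm iP&K\\K^*&-\mathrm iQ\end{pmatrix},$$
where
$$U=\eta\,\mathbb E(LL^*+\eta^2)^{-1},\quad V=\eta\,\mathbb E(L^*L+\eta^2)^{-1},\quad B=\mathbb E(L^*L+\eta^2)^{-1}L^*,$$
and
$$P=\eta+\sum A_iVA_i^*,\quad Q=\eta+\sum A_i^*UA_i,\quad K=A_0-\sum A_iBA_i.\tag{4}$$
Multiplying $M$ and $M^{-1}$ in both orders yields
$$PU+KB=1,\quad VQ+BK=1,\quad BP=VK^*,\quad QB=K^*U.\tag{5}$$

By uniqueness in (2) and the Tarski–Seidenberg theorem, these matrices are semialgebraic in $\eta$. Their entries thus have Puiseux expansions at zero. In particular, bounded entries converge.

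If $L$ is square, then $\operatorname{tr}U=\operatorname{tr}V$. If it is also injective, then
$$\operatorname{tr}V=\int\frac{\eta}{\lambda^2+\eta^2}\,dF_L(\lambda).$$
Karamata's Tauberian theorem for the Stieltjes transform then gives
$$\operatorname{tr}V\asymp\eta^\beta,\quad -1<\beta<1\quad\Longrightarrow\quad\alpha(L)=1+\beta.\tag{6}$$

### B. Scaling weights

We first show that the small $\eta$ asymptotics can be read in a fixed basis.

**Lemma 6.** *Let $X(\eta)>0$ be semialgebraic, with $X(2\eta)\asymp X(\eta)$. There is a fixed orthogonal decomposition $\bigoplus_t\mathcal X_t$ such that, with $D(\eta)=\bigoplus_t\eta^{t/2}$, the matrix $D^{-1}XD^{-1}$ has a positive definite limit.*

*Proof.* Each $x\ne0$ has a weight $w(x)$ defined by $\langle x,Xx\rangle\asymp\eta^{w(x)}$. Set $w(0)=\infty$. The sets $\{w\ge t\}$ are subspaces. Let $\mathcal X_t$ be the orthogonal complement of $\{w>t\}$ in $\{w\ge t\}$.

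The positive matrix $D^{-1}XD^{-1}$ has bounded diagonal blocks, so it converges to some $X^\circ\ge0$. The diagonal blocks of $X^\circ$ are positive definite. The doubling assumption gives $D(2)X^\circ D(2)\asymp X^\circ$. Hence $\ker X^\circ$ is invariant under $D(2)$ and is the sum of its intersections with the spaces $\mathcal X_t$. These intersections are zero. ∎

The lemma applies to $V$ and $P$. Write the resulting decompositions and scalings as
$$\mathbb C^n=\bigoplus_t\mathcal V_t,\quad V\asymp D^2,\qquad\qquad
\mathbb C^m=\bigoplus_t\mathcal W_t,\quad P\asymp\Delta^2.$$
All weights lie in $[-1,1]$, because $\eta\lesssim V,P\lesssim\eta^{-1}$. We use $\mathcal V_{\le t}$, $\mathcal V_{<t}$ and similar symbols for partial sums.

**Lemma 7.** *We have $L\mathcal V_{\le t}\subset\mathcal W_{\le t}$. If $\dim L\mathcal V\ge\dim\mathcal V$ for every $\mathcal V$, then $\mathcal V_{-1}=0$ and*
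$$\dim\mathcal V_t=\dim\mathcal W_t\qquad(t<1).$$
*If $L$ is full, the equality also holds for $t=1$.*

*Proof.* Put $C(Z)=P^{-1/2}ZV^{1/2}$. By (4), $C(A_i)$ is a contraction for $i\ge1$. By (5),
$$V^{-1}=Q+K^*P^{-1}K,\quad V^{-1/2}BP^{1/2}=C(K)^*,\quad P^{1/2}UP^{1/2}=1-C(K)C(K)^*.$$
Thus $C(K)$ is a contraction, and
$$Q\le V^{-1},\qquad U\le P^{-1}.\tag{7}$$
Moreover, $C(A_0)=C(K)+\sum C(A_i)C(K)^*C(A_i)$ is bounded.

Consequently the matrices
$$\Delta^{-1}A_iD\ \ (0\le i\le g),\qquad D^{-1}B\Delta,\qquad \Delta U\Delta,\qquad D^{-1}VD^{-1}$$
have limits $A_i^\circ,B^\circ,U^\circ,V^\circ$, with $V^\circ>0$. The block of $\Delta^{-1}A_iD$ from $\mathcal V_t$ to $\mathcal W_u$ is a constant times $\eta^{(t-u)/2}$. It must vanish for $u>t$, which proves the first assertion. It also follows that $f_tA_i^\circ=A_i^\circ e_t$, where $e_t$ and $f_t$ project onto $\mathcal V_t$ and $\mathcal W_t$.

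Since $\eta\Delta^{-2}\to f_1$ and $\eta D^2\to e_{-1}$, the first two equations in (5) become
$$\begin{aligned}
1&=f_1U^\circ+\sum A_i^\circ V^\circ A_i^{\circ*}U^\circ+A_0^\circ B^\circ-\sum A_i^\circ B^\circ A_i^\circ B^\circ,\\
1&=V^\circ e_{-1}+\sum V^\circ A_i^{\circ*}U^\circ A_i^\circ+B^\circ A_0^\circ-\sum B^\circ A_i^\circ B^\circ A_i^\circ.
\end{aligned}$$
Take traces against $f_t$ and $e_t$ and subtract. Because $\operatorname{tr}(f_tA_i^\circ Z)=\operatorname{tr}(e_tZA_i^\circ)$ for every $Z$, we obtain
$$\dim\mathcal W_t-\dim\mathcal V_t=\operatorname{tr}(f_tf_1U^\circ)-\operatorname{tr}(e_te_{-1}V^\circ).$$
If $\mathcal V_{-1}\ne0$, this gives $\dim L\mathcal V_{-1}<\dim\mathcal V_{-1}$, contrary to the assumption. The equalities for $t<1$ follow. For square $L$, comparison of total dimensions gives the equality for $t=1$. ∎

For a full pencil we therefore have $\eta V\to0$, so $L$ is injective. This recovers a result of Mai, Speicher and Yin [12]. In addition, all the spaces $\mathcal V_{\le t}$ are tight.

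### C. A criterion for a gap

The next argument combines the Fock space factorization used by Lehner [13] with the Hankel rank argument of Miyagawa [14].

**Lemma 8.** *If $V\lesssim\eta$, then $L$ has a bounded left inverse. This holds in particular if $\dim L\mathcal V>\dim\mathcal V$ for every $\mathcal V\ne0$.*

*Proof.* The assumption $V\lesssim\eta$ says that $L$ is injective and $|L|^{-1}\in L^2$. Thus $X_\eta=(L^*L+\eta^2)^{-1}L^*$ converges in $L^2$ to a left inverse $X$. We show that $X$ is bounded.

Realize $s_i=\ell_i+\ell_i^*$ on the full Fock space, with vacuum $\Omega$ and basis $e_w$ indexed by words. With $T_i=MH_i$, equation (2) gives
$$M(H-\mathrm i\eta)=\Big(1+\sum T_i\ell_i^*\Big)\Big(1+\sum T_i\ell_i\Big).$$
Iterating (3) shows that $\sum_wT_wMM^*T_w^*\le\eta^{-1}\operatorname{Im}M$, where $T_w$ is the product along $w$. The following series therefore converges, and the factorization identifies its sum:
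$$(H-\mathrm i\eta)^{-1}\Omega=\sum_w(-1)^{|w|}T_wM\otimes e_w.$$

Now $X_\eta$ is a block of this resolvent. Hence the Fock coefficients $c_w$ of any entry of $X_\eta$ have a Hankel matrix $(c_{uv})_{u,v}$ of rank at most $m+n$. The rank bound passes to the entries of $X$.

Finite Hankel rank gives a finite-dimensional representation $c_w=a^*R_wb$. It follows that $\sum_{|w|=k}|c_w|^2$ satisfies a linear recurrence in $k$. This sequence is summable, so it decays exponentially. Bożejko's inequality [15] states that a homogeneous Wick polynomial $Y$ of degree $k$ satisfies $\|Y\|\le(k+1)\|Y\|_2$. The expansion of $X$ thus converges in operator norm.

Finally, under the strict dimension inequality, Lemma 7 forces $\mathcal V_{<1}=0$. Hence $V\asymp\eta$. ∎

## IV. Irreducible pencils

### A. Preliminaries

Let $L$ be irreducible. Taking orthogonal complements shows that $L^*$ is irreducible too. By Lemma 7, $V$ and $P$ have a single common weight. So do $U$ and $Q$. Since $\operatorname{tr}U=\operatorname{tr}V$,
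$$U,V,P,Q\asymp\eta^\beta\,1.$$
Inequality (7) gives $\beta\ge0$. If $\beta=0$, then $\alpha=1$. If $\beta=1$, then $\alpha=\infty$ by Lemma 8. We assume from now on that $0<\beta<1$.

The proof of Lemma 7 shows that $B$ and $K$ converge. By (5), their limits $B^\circ$ and $K^\circ$ are mutually inverse. With $T_i=B^\circ A_i$, equation (4) gives
$$B^\circ L=1+\sum T_i^2+\sum T_is_i.\tag{8}$$
The matrices $T_i$ have no proper nonzero common invariant subspace, since such a subspace would be tight.

### B. Hermitian pencils

Suppose $L$ is equivalent to a hermitian pencil. Equivalence preserves $\alpha=1+\beta$, so we may assume $L=L^*$. Its own Green's function satisfies
$$\mathbb E(L-\mathrm i\eta)^{-1}=B+\mathrm iV\longrightarrow N_0:=B^\circ=N_0^*.$$

Apply (3) to $L$ and divide by $\eta^\beta$. We find that $V^\circ=\lim\eta^{-\beta}V>0$ is fixed by
$$\Psi(X)=\sum T_iXT_i^*.$$
This completely positive map is irreducible. By the Perron–Frobenius theorem for such maps [16], its fixed space is $\mathbb CV^\circ$, and its adjoint has a fixed point $\sigma>0$. The range of $1-\Psi$ is therefore $\{X:\operatorname{tr}\sigma X=0\}$.

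Consider all complex solutions near $(N_0,0)$ of
$$N^{-1}-A_0+z+\sum A_iNA_i=0.\tag{9}$$
The derivative of the left side is
$$(X,\zeta)\longmapsto-N_0^{-1}\big(X-\Psi(X)-\zeta N_0^2\big)N_0^{-1}.$$
Since $\operatorname{tr}\sigma N_0^2>0$, it is surjective with kernel $\mathbb C(V^\circ,0)$. The solutions thus form a smooth complex curve with coordinate $t=\operatorname{tr}\sigma(N-N_0)/\operatorname{tr}\sigma V^\circ$. On this curve,
$$N=N_0+tV^\circ+O(t^2),\qquad z=ct^k+O(t^{k+1}),\qquad k\ge2.$$
Here $k$ is finite and $c\neq0$, because the curve contains the Green's function at $z=\mathrm i\eta$. The symmetry $(N,z)\mapsto(N^*,\bar z)$ shows that $c$ is real.

For small $\eta$, the equation $z(t)=\mathrm i\eta$ has $k$ small roots. Their limiting directions are equally spaced and none is real. At least $\lfloor k/2\rfloor$ of them lie in the upper half-plane. Each of these gives a different solution of (9), with
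$$\operatorname{Im}N=(\operatorname{Im}t)V^\circ+O(|t|^2)>0.$$
Uniqueness in (2) forces $k\le3$. Hence $V\asymp\eta^{1/k}$ with $k\in\{2,3\}$, and $\alpha$ equals $3/2$ or $4/3$.

### C. Non-hermitian pencils

Suppose now that $L$ is not equivalent to a hermitian pencil. We show that $\beta=1/3$.

Put $\rho=\eta^\beta$, $G=(\lim V/\rho)^{1/2}$ and $J=G^{-1}B^\circ$. Make the substitutions
$$A_i\to JA_iG,\qquad K\to JKG,\qquad B\to G^{-1}BJ^{-1},$$
$$V\to G^{-1}VG^{-1},\quad P\to JPJ^*,\quad U\to (J^*)^{-1}UJ^{-1},\quad Q\to GQG.$$
Equations (4) and (5) remain valid, except that the terms $\eta$ in $P$ and $Q$ become $\eta JJ^*$ and $\eta G^2$.

We now have $B,K\to1$, $V/\rho\to1$ and $U/\rho\to\sigma$ for some $\sigma>0$. The last two equations in (5) give $P/\rho\to1$ and $Q/\rho\to\sigma$. Consequently
$$A_0=1+\sum A_i^2,\qquad\sum A_iA_i^*=1,\qquad\sum A_i^*\sigma A_i=\sigma.\tag{10}$$

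Define $\Phi(y)=\sum A_iyA_i$. We claim that, in the Hilbert–Schmidt norm,
$$y\ne0,\quad y-\Phi(y)\in\mathbb C\sigma\quad\Longrightarrow\quad\|\Phi(y)\|<\|y\|.\tag{11}$$
Put $z=\Phi(y)$. By (10),
$$\sum\|yA_i-A_i^*z\|^2=\|y\|^2-\|z\|^2.$$
If (11) fails, then $yA_i=A_i^*z$ for $i\ge1$. The same relation then holds for $i=0$, because
$$yA_0-A_0^*z=(y-z)-\sum A_i^*(y-z)A_i=0.$$
Thus $yL=L^*z$, and taking adjoints gives $z^*L=L^*y^*$.

At least one of $x=y+z^*$ and $x=\mathrm i(y-z^*)$ is nonzero. Both satisfy $xL=L^*x^*$. This relation gives $L(\ker x^*)\subset\ker x$, so $\ker x^*$ is tight. By irreducibility, a nonzero such $x$ is invertible. Then $xL$ is a hermitian pencil equivalent to $L$. This contradiction proves (11).

In particular, $1-\Phi$ is invertible. Write $B=1+b$, so that $K=1-\Phi(b)$. The equation $VQ+BK=1$ reads
$$b-\Phi(b)=b\Phi(b)-\rho^2(\sigma+o(1)).$$
Since $b\to0$, it follows that
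$$b=-\rho^2(y+o(1)),\qquad y=(1-\Phi)^{-1}\sigma.$$

Next take the trace of $BP=VK^*$ against $\sigma$. By (10), $\operatorname{tr}\sigma P=\eta\operatorname{tr}\sigma JJ^*+\operatorname{tr}\sigma V$. Therefore
$$\eta\operatorname{tr}\sigma JJ^*=-\operatorname{tr}\sigma bP-\operatorname{tr}\sigma V\Phi(b)^*.$$
Taking real parts and using $\sigma=y-\Phi(y)$, we get
$$\eta\operatorname{tr}\sigma JJ^*=\rho^3\big(\|y\|^2-\|\Phi(y)\|^2+o(1)\big).$$
The leading coefficient is positive by (11). Hence $\beta=1/3$, which completes the proof of Theorem 2. ∎

## V. Reducible pencils

### A. Triangular form

The subspaces $\mathcal V_-\subset\mathcal V_+$ put any pencil in the form
$$\begin{pmatrix}L_-&*&*\\0&L_0&*\\0&0&L_+\end{pmatrix},$$
where $L_0$ is the core. By maximality of $\mathcal V_+$, the pencil $L_+$ satisfies the strict dimension inequality of Lemma 8.

So does $L_-^*$. Indeed, let $0\ne\mathcal W\subset L\mathcal V_-$. Then $\mathcal V=\mathcal V_-\ominus L_-^*\mathcal W$ is a proper subspace of $\mathcal V_-$, and $L\mathcal V\perp\mathcal W$. Since $\mathcal V$ is not a maximizer, counting dimensions gives $\dim L_-^*\mathcal W>\dim\mathcal W$.

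Thus $L_-$ has a bounded right inverse and $L_+$ has a bounded left inverse. They allow us to remove the starred blocks by boundedly invertible row and column operations. Hence
$$\alpha(L)=\alpha(L_0),\tag{12}$$
with value $\infty$ when the core has size zero. The exponent of a nonempty core exists by (6) and Lemmas 7 and 8.

Now triangularize $L_0$ with irreducible diagonal blocks $L_1,\dots,L_r$. Each $L_j^{-1}$ is a corner of the affiliated operator $L_0^{-1}$, so $\alpha(L_0)\le\alpha(L_j)$. Also, $L_0$ is a product of unipotent polynomial matrices and the matrices $1\oplus L_j\oplus1$, each occurring once. Using (1), we conclude that
$$\max_j\frac1{\alpha(L_j)}\le\frac1{\alpha(L)}\le\sum_j\frac1{\alpha(L_j)}.\tag{13}$$
If every $L_j$ has exponent $\infty$, then $L_0$ is boundedly invertible.

### B. Centered pencils

We prove Theorem 1. By (12), we may assume that $L$ is full. The symmetry $s_i\mapsto-s_i$ gives $B=K=0$, so
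$$U^{-1}=\eta+\sum A_iVA_i^*,\qquad V^{-1}=\eta+\sum A_i^*UA_i.\tag{14}$$
By Lemma 7, $V$ and $P=U^{-1}$ have the same weights. Since $\operatorname{tr}U=\operatorname{tr}V$, the smallest and largest weights are opposite. By (6), they are $-(1-\alpha)$ and $1-\alpha$, where $0<\alpha\le1$.

**Upper bound on $\alpha$.** Give the source space the inner product $V^{-1}$ and the target space the inner product $U$. The adjoint of $A_i$ is then $A_i^\dagger=VA_i^*U$, and (14) becomes
$$\sum A_iA_i^\dagger=1-\eta U,\qquad\sum A_i^\dagger A_i=1-\eta V.$$

Let $\mathcal V$ be any tight subspace. Let $e$ and $f$ be the orthogonal projections onto $\mathcal V$ and $L\mathcal V$ for these inner products. They have equal ranks, and $fA_ie=A_ie$. In the corresponding Hilbert–Schmidt norm,
$$\sum\|fA_i-A_ie\|^2=\operatorname{tr}f(1-\eta U)-\operatorname{tr}e(1-\eta V)\le\eta\operatorname{tr}V\lesssim\eta^\alpha.\tag{15}$$

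Fix a half-open interval $[u,u+\alpha)$ containing a weight. Consider the full subquotient pencil
$$N:\ \mathcal V_{<u+\alpha}/\mathcal V_{<u}\longrightarrow\mathcal W_{<u+\alpha}/\mathcal W_{<u},$$
with coefficients $N_i$. We claim that it is a direct sum of irreducible pencils.

Any tight subspace of $N$ lifts to a tight subspace of $L$. The projections in (15) induce projections $\bar e$ and $\bar f$ onto the given subspace and its image.

On both subquotients, the induced squared norm is comparable to $\sum_t\eta^{-t}|x_t|^2$, summed over the weights in the interval. Let $\gamma<\alpha$ be the difference between the largest and smallest of these weights. In fixed Euclidean norms, (15) gives
$$\|\bar fN_i-N_i\bar e\|\lesssim\eta^{(\alpha-\gamma)/2}\longrightarrow0.$$

Pairs of projections with two prescribed ranges form a finite-dimensional affine space. Its image under the linear map $(\bar e,\bar f)\mapsto(\bar fN_i-N_i\bar e)_i$ is closed. Hence some such pair intertwines all the $N_i$ exactly. Every tight subspace of $N$ therefore splits off as a direct summand. This property passes to summands, and the claim follows by induction.

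The weights can be covered by $\lfloor2(1-\alpha)/\alpha\rfloor+1$ consecutive intervals of this kind. Thus $h\le2/\alpha-1$, that is,
$$\alpha\le\frac2{h+1}.$$

**Lower bound on $\alpha$.** We use the capacity functional from operator scaling [17], whose relation to semicircular elements appears in [8]. For $X,Y>0$ put
$$\varphi_\eta(X,Y)=\sum\operatorname{tr}(XA_iYA_i^*)-\log\det X-\log\det Y+\eta\operatorname{tr}(X+Y).$$
Consider curves $X=X_0^{1/2}e^{tS}X_0^{1/2}$ and $Y=Y_0^{1/2}e^{tT}Y_0^{1/2}$ with $S,T$ hermitian. Along them, $\varphi_\eta$ is an affine function plus a nonnegative combination of exponentials. These curves join any two pairs, so every critical point is a global minimum. By (14), $(U,V)$ minimizes $\varphi_\eta$. Consequently
$$2\eta\operatorname{tr}V\le\min\varphi_\eta-\inf\varphi_0.\tag{16}$$

For an irreducible centered pencil the single weight is zero. Thus $(U,V)$ converges to a positive definite critical point of $\varphi_0$. Direct sums of irreducible centered pencils therefore have minimizers of $\varphi_0$ as well.

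Replace $L$ by an equivalent upper triangular pencil with $h$ diagonal blocks of this type. Let $(X_j,Y_j)$ be minimizers for these blocks, and let $\kappa$ be the sum of the minimum values.

Then $\inf\varphi_0\ge\kappa$. To see this, write $X=R^*R$ and $Y=SS^*$ with $R,S$ upper triangular. The determinants factor over the diagonal blocks. Dropping the off-diagonal blocks of $RA_iS$ can only decrease $\sum\|RA_iS\|^2$.

For $0<\varepsilon<1$ take
$$X=\bigoplus_j\varepsilon^{(h+1)/2-j}X_j,\qquad Y=\bigoplus_j\varepsilon^{j-(h+1)/2}Y_j.$$
The block $(j,k)$ with $j<k$ contributes $O(\varepsilon^{k-j})$, and the determinant scalings cancel. Hence
$$\varphi_\eta(X,Y)\le\kappa+O\big(\varepsilon+\eta\varepsilon^{-(h-1)/2}\big).$$
Choose $\varepsilon=\eta^{2/(h+1)}$. Then (16) gives $\eta^\alpha\lesssim\eta^{2/(h+1)}$, so $\alpha\ge2/(h+1)$. This proves Theorem 1. ∎

### C. Polynomials

The first assertion of Theorem 3 follows from linearization, (13) and Theorem 2.

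For the others we use Cohn's factorization theory [18, Chapter 3]. Consider square matrices over $\mathbb C\langle x_1,\dots,x_g\rangle$ that do not factor through a smaller size. Each has a finite length, namely its number of irreducible factors. Length is additive under products, is unchanged by adding an identity block, and vanishes exactly on invertible matrices.

A linearization $L$ of $p$ thus has length $k$. It is full in our sense, because a subspace with $\dim L\mathcal V<\dim\mathcal V$ would give a factorization through a smaller size. At most $k$ of its diagonal blocks $L_j$ are noninvertible over the free algebra. The others are boundedly invertible over $\mathcal M$.

Every block has $\alpha(L_j)\ge1$, so (13) gives $\alpha(p)\ge1/k$. For $k=1$, the two bounds in (13) coincide and Theorem 2 applies. This proves Theorem 3. ∎

Now let $p$ be selfadjoint of degree $d\geq1$. For every real $E$, the polynomial $p-E$ has at most $d$ irreducible factors. It is injective because its linearization is full. Hence
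$$\mu_p([E-\lambda,E+\lambda])\lesssim\lambda^{1/d}.$$

The Cauchy transform of $\mu_p$ is algebraic [1]. Thus $\mu_p$ has a density that is analytic off a finite set and has one-sided Puiseux expansions at the exceptional points. At each such point $E$, the last estimate bounds the density by $C|x-E|^{1/d-1}$. Integration proves the inequality in Corollary 4. The polynomial $s_1^d$ shows that the exponent is optimal. ∎

### D. Free groups

To prove Corollary 5, we express Haar unitaries through semicircular variables using only bounded inverses.

Let $c_1,c_2$ be free standard circular elements. By [19, Section 5], $z=c_1^{-1}c_2$ is $R$-diagonal, and the symmetrized law $\nu$ of $|z|$ is the standard Cauchy law. For an $R$-diagonal element, $z+z^*$ has law $\nu\boxplus\nu$. This follows from the alternating cumulant formula in the bounded case [20], and extends by truncating $|z|$.

Thus $x=(z+z^*)/2$ is standard Cauchy. Its Cayley transform is a Haar unitary:
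$$u=(x-\mathrm i)(x+\mathrm i)^{-1}=1-2\mathrm i\,c_1^*w^{-1}c_1,\qquad
w=\tfrac12(c_2c_1^*+c_1c_2^*)+\mathrm i\,c_1c_1^*.$$

We check that $w^{-1}$ is bounded. Suppose $w\xi_j\to0$ for unit vectors $\xi_j$. Taking the imaginary part of $\langle\xi_j,w\xi_j\rangle$ gives $c_1^*\xi_j\to0$, and then $c_1c_2^*\xi_j\to0$. Consequently
$$\begin{pmatrix}c_1^*&0\\c_2^*&-1\\0&c_1\end{pmatrix}\begin{pmatrix}\xi_j\\c_2^*\xi_j\end{pmatrix}\longrightarrow0.$$
The coefficients of this pencil span the matrix units $E_{11},E_{21},E_{22},E_{32}$. They map every line onto a span of dimension at least two, and $\mathbb C^2$ onto $\mathbb C^3$. This contradicts Lemma 8. So $w$ is bounded below, and it is invertible because $\mathcal M$ is finite.

Use a separate free pair $(c_1,c_2)$ for each group generator. A matrix over the group algebra then becomes a polynomial matrix in the semicircular variables and the bounded operators $w_j^{-1}$ and $(w_j^*)^{-1}$.

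After linearization, it is the Schur complement of a polynomial matrix with respect to a boundedly invertible block, namely a direct sum of copies of $w_j$ and $w_j^*$. These operations preserve $\alpha$, so Theorem 3 applies.

For a free group of rank $r\ge2$, the adjacency operator has a square root edge at $2\sqrt{2r-1}$. Subtracting this number gives an element with $\alpha=3/2$. ∎

## VI. Examples

### A. Correlated entries

Consider the centered pencils
$$\begin{pmatrix}s_1&s_2\\0&s_1\end{pmatrix},\qquad\begin{pmatrix}s_1&s_1\\0&s_1\end{pmatrix}.$$
They have the same variance profile. Their heights are $2$ and $1$, so their exponents are $2/3$ and $1$.

More generally, let $N$ be the nilpotent Jordan block of size $n$, and let $J$ reverse the order of the coordinates. The hermitian pencil $Js_1+JNs_2$ has a single chain of tight subspaces, so its height is $n$. Its density therefore has order $|x|^{-(n-1)/(n+1)}$ at the origin. By Theorem 1, no centered pencil of size $n$ is more singular.

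### B. The three irreducible exponents

The pencils $s_1$ and $s_1-2$ have exponents $1$ and $3/2$. For $c-1$ with $c$ standard circular, equations (4) and (5) reduce to
$$V(V+\eta)^2=\eta.$$
Thus $V\sim\eta^{1/3}$ and $\alpha(c-1)=4/3$. All the values in Theorem 2 occur, since $s_1-3$ is invertible.

### C. Products of free factors

Let $X$ be injective with $\alpha(X)<2$, and put $\delta=\tau\big(\eta^2(X^*X+\eta^2)^{-1}\big)$. Then $\delta\asymp\eta^{\alpha(X)}$, and the $S$ transform of $X^*X$ satisfies
$$S(\delta-1)=\frac{\delta}{(1-\delta)\eta^2}\asymp\delta^{1-2/\alpha(X)}.$$
By Voiculescu's multiplication law [21], the quantity $2/\alpha-1$ is additive under products of $*$-free factors.

A product of $j$ free copies of $s-2$ and $k$ free copies of $c-1$, with $j+k\geq1$, therefore has
$$\alpha=\frac{12}{6+2j+3k}.$$
Every number $12/m$ with integer $m\ge8$ occurs in this way.

## VII. Summary

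For a centered pencil, the singularity exponent is determined by one integer, the height of its core. With a nonzero mean, irreducibility leaves only the bulk, cusp and edge exponents. These results give the optimal Hölder exponent for polynomials in semicircular variables and the largest finite Novikov–Shubin invariant over free groups.

For reducible pencils with nonzero mean we have proved only the bounds (13). We expect that the numbers $12/m$ with $m\ge8$ exhaust the finite exponents in that case too, but we have not proved this.
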